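\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\C}{{\mathbf C}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\renewcommand{\P}{{\mathbf P}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\db}{\bar\partial}
\newcommand{\Tor}{\operatorname{Tor}}

\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{remarks}[equation]{Remarks}
\numberwithin{equation}{section}

\title{A note on Bertini's Theorem for the Exponential Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\C^n$ and $W\subset(\C^*)^n$ be irreducible algebraic varieties,
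of any dimensions and with any singularities. We prove that a general translate
of $X$ meets each component of $\exp^{-1}(W)$ in an irreducible analytic set,
provided that a numerical condition holds. For free pairs this condition is
also necessary. On such an intersection, holomorphic functions of polynomial
growth are rational and bounded ones are constant. The exceptional translates
have Hausdorff codimension at least two, and an example shows that this is
sharp.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\C^n$ and $W\subset G=(\C^*)^n$ be closed irreducible algebraic
subvarieties, $Z$ an irreducible component of $\exp^{-1}(W)$, and
\[
Y_a=(X+a)\cap Z,\qquad a\in\C^n .
\]
If $A\subset\R^n$ is a rational linear subspace, a basis of $A\cap\Z^n$ defines
a linear map on $\C^n$ and a monomial map on $G$. We denote both by $\pi_A$
and set
\[
e(A)=\dim\pi_A(X)+\dim\pi_A(W)-\dim A,\qquad e(X,W)=\min_{A\ne0}e(A).
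\]
The pair $(X,W)$ is \emph{free} if no $\pi_A$ with $A\neq0$ is constant on $X$
or on $W$. This is automatic when $e(X,W)\ge1$. We say that a property holds
for \emph{general} $a\in\C^n$ if it holds outside a set of Hausdorff dimension
at most $2n-2$.

The inequality $e(X,W)\ge0$ is the rotundity condition of Zilber \cite{Z},
whose exponential-algebraic closedness conjecture predicts that $\exp(X)$ then
meets $W$ if the pair is free. Gallinaro \cite{G} proved this for linear $X$.
We are concerned with the question which comes after existence: when is $Y_a$
irreducible?

For algebraic equations on a torus, questions of this kind were answered by
Khovanskii \cite{K} and by Fuchs, Mantova and Zannier \cite{FMZ}. The closest
transcendental results known to us concern hypersurfaces. Rubel, Squires and
Taylor \cite{RST} proved the irreducibility of $f_1(z_1)+\dots+f_n(z_n)$ for
$n\geq 3$ and nonconstant entire $f_j$. Demailly \cite{D} proved that
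holomorphic functions of polynomial growth on the curve $e^x+e^y=1$ are
polynomials. Simpson \cite{S} proved a Lefschetz theorem for the leaves of a
holomorphic one-form. The usual proofs of Bertini's theorem do not apply to
$Y_a$, because the map $Z\times X\to\C^n$ whose fibres are the $Y_a$ is in
general neither algebraic nor proper. Nor is there a Liouville theorem for
fibres of arbitrary entire maps, as Fatou--Bieberbach domains show
(\cite{RR}, Example 9.4; see also \cite{F}).

We show that, for a free pair and general $a$, the set $Y_a$ is empty, has
infinitely many components, or is irreducible, according as $e(X,W)$ is
negative, zero or positive. In the last case every holomorphic function of
polynomial growth on $Y_a$ is rational (see Theorem \ref{main}). An example
shows that the bound on the exceptional set cannot be lowered and that
``rational'' cannot be replaced by ``polynomial'' (see Proposition
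\ref{example}). We deduce an analogue of Khovanskii's criterion for exponential
sums with arbitrary polynomial exponents (see Corollary \ref{sums}). The
theorem says nothing about a prescribed translate such as $a=0$, so it does not
decide Zilber's conjecture.

The passage from holomorphic complexes to weighted $\db$-equations follows
H\"ormander \cite{H67}. The cell decomposition used below is that of Bondal
\cite{B}, and the correspondence between negative line bundles and open
polytopes is familiar from \cite{FLTZ}.

\section{A vanishing theorem}

We first compute the cohomology with polynomial growth of a resolution of the
intersection. This is done in five lemmas. We write $\|x\|=2+|x|$, and
\emph{polynomial growth} means a bound by a power of $\|x\|$.

Let $P$ be a smooth projective toric compactification of $G$, with boundary
divisors $D_\rho$ and primitive ray vectors $\nu_\rho$. Fix an ample divisor
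$H=\sum h_\rho D_\rho$, and let
$\Delta=\{\beta\in\R^n:\beta\cdot\nu_\rho\ge-h_\rho\text{ for all }\rho\}$.
Put $h(z)=\log\sum_v|e^{v\cdot z}|$, where $v$ runs over the vertices of
$\Delta$. Up to a bounded term, $h$ is the support function of $\Delta$
evaluated at $\Re z$.

For $k\ge0$ let $\cD^q_k(\C^n)$ be the space of $(0,q)$-currents $u$ such that
$e^{kh}u$ is tempered. Define $\cD_k^q(\C^{n+1})$ in the same way, with
coordinates $x=(z,y)$ and with $h$ independent of $y$. For $k\ge1$ let $U_k$ be
the interior of $k\Delta$, and let $M_k$ be the space of restrictions to $U_k$
of distributions on $\R^n$. It is a $\C[z]$-module on which $z_j$ acts as
$\partial/\partial\beta_j$.

\begin{lemma}\label{laplace}
Let $k\ge1$. The complex $(\cD^\bullet_k(\C^n),\db)$ has cohomology only in
degree $n$, where it is the $\C[z]$-module $M_k$. If $k>k'\ge1$ and
$m\in(k-k')\Delta\cap\Z^n$, then multiplication by $e^{m\cdot z}$ induces the
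map $M_k\to M_{k'}$ which translates by $-m$ and then restricts.
\end{lemma}

\begin{proof}
For a smooth function $b$ supported in $k\Delta$ put
$\hat b(z)=\int b(\beta)e^{\beta\cdot z}d\beta$. By the Paley--Wiener theorem,
$b\mapsto\hat b$ is a topological isomorphism onto the space of entire
functions in $e^{kh}\cS$, where $\cS$ is the Schwartz space. The dual of the
space of these $b$ is $M_k$. Thus
\[
u\longmapsto\Bigl(b\mapsto\int u\wedge\hat b\,dz_1\wedge\dots\wedge dz_n\Bigr)
\]
maps $\cD^n_k(\C^n)$ to $M_k$. This map kills exact currents, has the stated
compatibilities, and is onto by the Hahn--Banach theorem. It remains to show
that a closed $u\in\cD^q_k(\C^n)$ is exact (zero, if $q=0$), where for $q=n$ we
assume that its image in $M_k$ vanishes. To simplify notation let $k=1$.

Write the Dirac measure as the Laplacian of a compactly supported distribution
plus a test function. Convolving with $u$, we see that $u$ is cohomologous to a
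smooth form. So we may assume that $u$ is smooth and
$|u|\le\|z\|^{N_0}e^{-h}$.

Fix $b$ as above with $\int b=1$. For a large integer $N$ define a
plurisubharmonic function $\psi$ by
\[
e^{\psi(z)}=\sum_v\ \sum_{t=1/2,\,1/4,\,\dots}
t^{2N+2}\,\bigl|e^{(1-t)v\cdot z}\,\hat b(tz)\bigr|^2 .
\]
We claim that
\begin{equation}\label{weight}
C^{-1}\|z\|^{-2N-2}e^{2h}\le e^{\psi}\le C\|z\|^{-2N}e^{2h}.
\end{equation}
The upper bound follows from $|\hat b(tz)|\le Ct^{-N}\|z\|^{-N}e^{th(z)}$. For
the lower bound keep one term, in which $\Re(v\cdot z)$ is maximal and $t\|z\|$
is comparable to a small constant.

Put $\|\xi\|_j^2=\int|\xi|^2e^{-\psi}(1+|z|^2)^{-j}$. For large $N$ we have
$\int|u||\xi|\le C\|\xi\|_4$. We show that $\int u\wedge\xi=0$ for every closed
$(n,n-q)$-form $\xi$ with $\|\xi\|_2<\infty$.

If $q<n$, then $\xi=\db\eta$ with $\|\eta\|_4<\infty$ by \cite{H90}, Theorem
4.4.2, and Stokes' formula with cut-off functions applies. If $q=n$, the
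coefficient $g$ of $\xi$ is entire, and $|g|\le C\|z\|^{2-N}e^h$ by the mean
value inequality. For $0<t\le1/2$ the functions $g((1-t)z)\hat b(tz)$ belong to
$e^h\cS$, so they are annihilated by $u$. They satisfy the bound for $g$
uniformly in $t$ and tend to $g$ as $t\to0$. Dominated convergence gives the
assertion.

Now let $\xi$ be any test form of bidegree $(n,n-q)$. By the same theorem there
is $\xi'$ with $\db\xi'=\db\xi$ and $\|\xi'\|_2\le C\|\db\xi\|_0$. Hence
\[
\Bigl|\int u\wedge\xi\Bigr|=\Bigl|\int u\wedge\xi'\Bigr|\le C\|\db\xi\|_0 .
\]
For $q=0$ this says $u=0$. For $q>0$ the Hahn--Banach theorem gives $u=\db w$
with $\int|w|^2e^\psi<\infty$, and $e^hw$ is tempered by \eqref{weight}.
\end{proof}

\begin{lemma}\label{variable}
For $k\ge0$ the inclusion
$\cD^\bullet_k(\C^n)\otimes_\C\C[y]\to\cD^\bullet_k(\C^{n+1})$ is a
quasi-isomorphism. So is $\C[z,y]\to\cD_0^\bullet(\C^{n+1})$.
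\end{lemma}

\begin{proof}
The operator $\partial/\partial\bar y$ commutes with $e^{kh}$, and it is onto
on tempered distributions by \cite{H58}. An element of its kernel has a partial
Fourier transform in $y$ which is of finite order and is supported where the
dual variable vanishes. It is therefore a polynomial in $y,\bar y$ with
tempered coefficients, and $\bar y$ does not occur. This proves the first
assertion. For $k=0$ the argument applies to each variable in turn.
\end{proof}

For the rest of this section we assume that the closure $\bar W$ of $W$ in $P$
is \emph{transversal}, that is, smooth and transversal to every $G$-orbit.

The hyperplanes $\{\beta\cdot\nu_\rho=l\}$, $l\in\Z$, cut $\R^n$ into
relatively open convex polytopes, which we call cells. There are finitely many
cells modulo $\Z^n$, and each $U_k$ is a union of cells. Let $A_\sigma$ be the
linear subspace parallel to a cell $\sigma$. Choose a rational point
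$\alpha\in\sigma$ and set
\[
L_\sigma=\sum_\rho\lceil\alpha\cdot\nu_\rho\rceil D_\rho,\qquad
B_\sigma=\sum_\rho\bigl(\lceil\alpha\cdot\nu_\rho\rceil
-\alpha\cdot\nu_\rho\bigr)D_\rho .
\]
Then $L_\sigma$ does not depend on $\alpha$, and $L_\sigma\sim_\Q B_\sigma$. By
Demazure vanishing (\cite{CLS}, Theorem 9.3.5), $H^q(P,-L_\sigma)=0$ except
when $q=0$ and $\alpha\in\Z^n$, in which case $L_\sigma$ is trivial. We put
\[
\tilde H^q(\sigma)=\operatorname{coker}
\bigl(H^q(P,-L_\sigma)\to H^q(\bar W,-L_\sigma)\bigr)
\]
and
\begin{equation}\label{lambda}
\lambda=\inf\{\,q+\dim\pi_{A_\sigma}(X)-\dim\sigma\;:\;
\tilde H^q(\sigma)\ne0\,\}.
\end{equation}

\begin{lemma}\label{kv}
$\tilde H^q(\sigma)=0$ for $q<\dim\pi_{A_\sigma}(W)$.
\end{lemma}

\begin{proof}
If $\nu_\rho$ is not orthogonal to $A_\sigma$, then
$\alpha\cdot\nu_\rho\notin\Z$. Hence the characters in $A_\sigma\cap\Z^n$ have
poles only along the support of $B_\sigma$. It now suffices to recall the
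following form of Kawamata--Viehweg vanishing (cf.\ \cite{EV}). Let $V$ be a
projective manifold and $L$ a divisor with $L\sim_\Q B$, where $B$ has simple
normal crossings and coefficients in $[0,1)$. Suppose that $r\ge1$
algebraically independent rational functions have poles only along the support
of $B$. Then $H^q(V,-L)=0$ for $q<r$.

Indeed, if $\dim V>r$, these groups inject into those of a general sufficiently
ample hypersurface, which satisfies the same hypotheses. If $\dim V=r$, then
$B\sim_\Q B'+B''$ with $B'$ effective and $B''$ ample. For small rational
$\epsilon>0$ the boundary $(1-\epsilon)B+\epsilon B'$ is Kawamata log terminal,
and $L$ minus this boundary is ample. The usual vanishing theorem applies.
\end{proof}

Choose a polynomial $Q$, not identically zero on $X$, such that
\[
X^*=\{(z,y)\in X\times\C:\ yQ(z)=1\}
\]
is smooth and, for every cell $\sigma$, all nonempty fibres of $\pi_{A_\sigma}$
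on $X^*$ have codimension $\dim\pi_{A_\sigma}(X)$. This is possible because
there are only finitely many spaces $A_\sigma$. Let $\C[z_A]\subset\C[z]$ be
the subring generated by the linear forms $\beta\cdot z$ with $\beta\in A$.

\begin{lemma}\label{tor}
Let $A=A_\sigma$ and let $N$ be any $\C[z_A]$-module. Then
\[
\Tor_l^{\C[z_A]}(N,\C[X^*])=0\qquad\text{for }l>\dim A-\dim\pi_A(X).
\]
\end{lemma}

\begin{proof}
We may replace $\C[X^*]$ by its local ring $R$ at a closed point. Let
$r=\dim\pi_A(X)$. Write $\C[z_A]=\C[t,t']$, where $t$ consists of $r$ general
linear forms. The fibre of $t$ through the point has codimension $r$, so $R$ is
flat over $\C[t]$. Let $T'$ be new variables, one for each $t'_j$. The Koszul
complex of the elements $T'_j-t'_j$ of $R[T']$ is a resolution of $R$ by flat
$\C[t,T']$-modules. Its length is $\dim A-r$.
\end{proof}

Choose a resolution $E_\bullet\to\cO_{\bar W}$ on $P$, possibly infinite, with
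\[
E_0=\cO_P,\qquad E_j=\cO_P(-k_jH)^{b_j},\qquad 0=k_0<k_1<k_2<\cdots .
\]
Over $G$ its differentials are matrices of Laurent polynomials with exponents
in $(k_j-k_{j-1})\Delta$. Choose also a finite free resolution $F_\bullet$ of
$\C[X^*]$ over $\C[z,y]$ with $F_0=\C[z,y]$. Substituting $w=e^z$, we obtain a
total complex $\cT$ with terms
\[
\cT^p=\bigoplus_{q-j-l=p}
\cD^q_{k_j}(\C^{n+1})^{b_j}\otimes_{\C[z,y]}F_l .
\]

\begin{lemma}\label{vanishing}
The natural map $\C[X^*]\to H^0(\cT)$ is injective if $\lambda\ge0$, and
bijective if $\lambda\ge1$.
\end{lemma}

\begin{proof}
The terms with $j=0$ form a subcomplex, which is quasi-isomorphic to $\C[X^*]$
by Lemma \ref{variable}. Let $\cT_+$ be the quotient. We have to show that
$H^p(\cT_+)=0$ for $p<\lambda$. By Lemmas \ref{laplace} and \ref{variable},
\begin{equation}\label{plus}
H^p(\cT_+)=H_{n-p}\bigl(\mathcal M_\bullet\otimes_{\C[z]}F_\bullet\bigr),
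\qquad\mathcal M_j=M_{k_j}^{\,b_j}\quad(j\ge1).
\end{equation}
The tensor product here is the algebraic one.

Filter $M_k$ by the submodules of elements supported in the union of the cells
of dimension at most $i$, for $0\le i\le n$. The differentials of
$\mathcal M_\bullet$ respect this filtration. Let $N_\sigma$ be the space of
distributions supported in $\bar\sigma$, modulo those supported in
$\bar\sigma\setminus\sigma$.

A distribution supported in a finite union of compact convex polytopes is a sum
of distributions each supported in one of them, because polyhedra are regularly
situated (\cite{M}, Chapter VII, \S1). Apply this to compactly supported
extensions of elements of $M_k$. It shows that the $i$-th graded piece of $M_k$
is the direct sum of the $N_\sigma$ over the $i$-dimensional cells
$\sigma\subset U_k$.

We collect the integral translates of each cell. The graded complex of
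$\mathcal M_\bullet$ becomes the direct sum, over the cells modulo $\Z^n$, of
complexes $N_\sigma\otimes_\C C_\bullet(\sigma)$. Here $C_j(\sigma)$ is the sum
of $b_j$ copies of the vector space with basis $(\alpha+\Z^n)\cap U_{k_j}$,
where $\alpha\in\sigma$. A monomial $w^m$ in the differential sends the basis
element $\beta$ to $\beta-m$ if this lies in $U_{k_{j-1}}$, and to zero
otherwise.

The monomial $w^m$ is a section of $K_P+kH+L_\sigma$ exactly when
$m+\alpha\in U_k$. For $k\ge1$ this divisor has no higher cohomology, by
Kawamata--Viehweg vanishing. By Serre duality, $E_j(-L_\sigma)$ has cohomology
only in degree $n$ for $j\ge1$, and
$C_\bullet(\sigma)=H^n(P,E_{\bullet\ge1}(-L_\sigma))$ as complexes. Since
$E_{\bullet\ge1}$ resolves the ideal sheaf $\mathcal I$ of $\bar W$, we get
\[
H_j(C_\bullet(\sigma))=H^{n+1-j}(P,\mathcal I(-L_\sigma))
=\tilde H^{n-j}(\sigma).
\]

A compactly supported distribution with support in an affine subspace is, in a
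unique way, a finite sum of normal derivatives of distributions on that
subspace (\cite{H83}, Theorem 2.3.5). Hence
$N_\sigma=N\otimes_{\C[z_A]}\C[z]$ for some $\C[z_A]$-module $N$, where
$A=A_\sigma$. As $F_\bullet$ is also a free resolution over $\C[z_A]$, Lemma
\ref{tor} gives
\[
H_l(N_\sigma\otimes_{\C[z]}F_\bullet)=0
\qquad\text{for }l>\dim\sigma-\dim\pi_A(X).
\]
Thus $\sigma$ can contribute to \eqref{plus} only if $n-p=(n-q)+l$ with
$\tilde H^q(\sigma)\ne0$ and $l\le\dim\sigma-\dim\pi_A(X)$. In that case
$p\ge\lambda$.
\end{proof}

\section{The general translate}

We now identify $H^0(\cT)$ with a space of functions on the intersection. Until
Theorem \ref{main} we keep the assumption that $\bar W$ is transversal, and $Z$
denotes the whole of $\exp^{-1}(W)$. Put
\[
X_a^*=X^*+(a,0),\qquad Y_a^*=X_a^*\cap(Z\times\C).
\]
Translating $X$, $Q$ and $F_\bullet$ by $a$ does not change $\lambda$.

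Let $\cK_\bullet$ be the complex $\exp^*E_\bullet\otimes F_\bullet$ of
holomorphic vector bundles on $\C^{n+1}$, with differential $d$. We measure its
sections with the weight $e^{k_jh}$ on the factor $\exp^*E_j$. Only degrees up
to $n+3$ will be used. Let $B_N(x)$ be the ball with centre $x$ and radius
$\|x\|^{-N}$.

We shall need local equations with bounds. There is a number $N_0$ such that,
on every $B_{N_0}(x)$, the manifolds $Z\times\C$ and $X^*$ are defined by
holomorphic maps $s$ and $t$ with the following properties.
\begin{enumerate}
\item[(a)] The number of components of each map is the codimension.
\item[(b)] The complexes $\exp^*E_\bullet$ and $F_\bullet$ are homotopy
equivalent to the Koszul complexes of $s$ and $t$, by maps which are the
identity in degree zero. These maps, the homotopies, $s$ and $t$ are bounded by
$\|x\|^{N_0}$.
\item[(c)] Both $|s|+|\bigwedge ds_i|$ and $|t|+|\bigwedge dt_i|$ are at least
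$\|x\|^{-N_0}$.
\end{enumerate}
To see this, cover $P$ by finitely many affine open sets, and $\C^{n+1}$ by
finitely many principal open sets, on which the ideals have the right number of
generators. Away from the variety one takes $(1,0,\dots,0)$. Two free
resolutions over an affine open set are homotopy equivalent. The bounds for $t$
follow from the Nullstellensatz. Those for $s$ follow from the compactness of
$P$, since $\exp:\C^n\to P$ is Lipschitz and the invariant vector fields span
the normal bundle of $\bar W$. The same statements hold for $X_a^*$, with $N_0$
depending on $a$.

For $u\in Z$ and $x=(z,y)\in X^*$ let $\mu(u,x)=u-z$, and let $\theta(u,x)$ be
the $n$-th largest singular value of the complex linear map
$d\mu:T_uZ\oplus T_xX^*\to\C^n$. It is zero if this map is not onto. Call $a$
\emph{tame} if there is $N$ such that
\[
|\mu(u,x)-a|+\theta(u,x)\ge\|x\|^{-N}
\qquad\text{for all }(u,x)\in Z\times X^* .
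\]

\begin{lemma}\label{tame}
A general $a$ is tame.
\end{lemma}

\begin{proof}
It is enough to treat $|a|\le C$. Let $R\ge2$ be a power of two, and consider
the pairs $(u,x)$ with $R\le\|x\|\le2R$ and $|\mu(u,x)|\le C+1$. By (b), (c)
and the implicit function theorem, they are covered by the images of the unit
ball under at most $R^{N_1}$ holomorphic charts of $Z\times X^*$. We may
arrange that each chart is defined on the ball of radius two and has image of
diameter at most one.

In these charts the derivatives of $\mu$ of each order are uniformly bounded.
Where $\theta\le\delta$, the last two of its $2n$ real singular values are
$O(\delta)$. Let $\eta>0$. By Yomdin's quantitative Sard theorem \cite{Y}, the
values at such points of one chart can be covered by
$C_\eta\delta^{-(2n-2+\eta)}$ balls of radius $\delta$.

Take $\delta=R^{-N}$ and double the radii. For every $N$, the balls obtained
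from all $R$ and all charts cover the non-tame points with $|a|\le C$. The sum
of the $(2n-2+2\eta)$-th powers of their radii is $O(\sum_RR^{N_1-\eta N})$,
which tends to zero as $N\to\infty$.
\end{proof}

In the next two lemmas $a$ is tame, and $\cK_\bullet$ and $\cT$ are formed with
$X_a^*$. Note that $Y^*_a$ is then smooth.

\begin{lemma}\label{local}
For every $N$ there is $N'>N$ such that the following holds at every point
$x\in\C^{n+1}$.
\begin{enumerate}
\item
A holomorphic function on $Y_a^*\cap B_N(x)$ bounded by $\|x\|^N$ agrees on
$Y_a^*\cap B_{N'}(x)$ with a holomorphic function on $B_{N'}(x)$ bounded by
$\|x\|^{N'}$.
\item
Let $u$ be a holomorphic section of $\cK_i$ on $B_N(x)$ bounded by $\|x\|^N$,
where $i\le n+1$. Assume that $du=0$ if $i\ge1$, and that $u$ vanishes on
$Y_a^*$ if $i=0$. Then $u=dv$ on $B_{N'}(x)$, with $v$ holomorphic and bounded
by $\|x\|^{N'}$.
\end{enumerate}
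\end{lemma}

\begin{proof}
By (b) we may replace $\cK_\bullet$ by the Koszul complex of $g=(s,t)$. Let
$N_2$ be large, independently of $x$. If $|g(x)|\ge\|x\|^{-N_2}$, then on a
smaller ball of the required kind one component of $g$ has a reciprocal with a
polynomial bound. This ball misses $Y_a^*$, and division by that component
contracts the complex.

Suppose that $|g(x)|<\|x\|^{-N_2}$. By (c) there are points $x'\in Z\times\C$
and $x''\in X_a^*$ whose distance from $x$ is at most $|g(x)|$ times a fixed
power of $\|x\|$. The maps $ds(x')$ and $dt(x'')$ have right inverses bounded
by a fixed power of $\|x\|$. By tameness, so has the addition map from the
direct sum of their kernels onto $\C^{n+1}$. Hence so has $(ds(x'),dt(x''))$,
and therefore also $dg(x)$ if $N_2$ is large.

By the inverse function theorem, $g$ is now part of a coordinate system on a
polydisc centred at a point of $Y_a^*$. For large $N_2$ and $N'$ this polydisc
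lies between $B_{N'}(x)$ and $B_N(x)$, and the change of coordinates has
polynomial bounds. For (i), extend the function so that it is independent of
$g$. For (ii), use the contraction of the Koszul complex given by successive
division by the coordinates $g_j$. Its bounds follow from the maximum
principle.
\end{proof}

\begin{lemma}\label{extension}
If $\lambda\ge0$, then $Y_a^*$ is Zariski dense in $X_a^*$. If $\lambda\ge1$,
then every holomorphic function of polynomial growth on $Y_a^*$ is the
restriction of a polynomial in $(z,y)$, and $Y_a^*$ is connected.
\end{lemma}

\begin{proof}
Let $\varphi$ be holomorphic of polynomial growth on $Y_a^*$. We construct
increasing numbers $N^{(0)},\dots,N^{(n+1)}$ and holomorphic sections
$u_{x_0\dots x_i}$ of $\cK_i$ on $B_{N^{(i)}}(x_0)$, bounded by
$\|x_0\|^{N^{(i)}}$. There is one such section for each $x_0$ and each choice
of $x_1,\dots,x_i$ in that ball. For $i=0$ take the local extensions of
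$\varphi$ given by Lemma \ref{local}(i). For $i\ge1$ use Lemma \ref{local}(ii)
to solve
\[
du_{x_0\dots x_i}=\sum_j(-1)^ju_{x_0\dots\widehat{x_j}\dots x_i}.
\]
If $N^{(i)}$ is large, the right side is defined on a ball about $x_0$ of the
kind allowed there. It vanishes on $Y_a^*$ for $i=1$, and it is killed by $d$
for $i>1$.

Take a partition of unity $\chi_\nu$ with supports in balls $B_N(x_\nu)$, where
$N$ is much larger than $N^{(n+1)}$. We can choose it so that the gradients and
the multiplicity of the cover have polynomial growth. Set
\[
\xi_i=\sum\chi_{\nu_0}\,\db\chi_{\nu_1}\wedge\dots\wedge\db\chi_{\nu_i}\;
u_{x_{\nu_0}\dots x_{\nu_i}} .
\]
These smooth forms have polynomial growth, and $d\xi_i=\db\xi_{i-1}$. With
suitable signs they make up a cocycle $\xi\in\cT^0$, and $\xi_0=\varphi$ on
$Y_a^*$.

Assume $\lambda\ge1$. By Lemma \ref{vanishing} there is a polynomial $f$ such
that $\xi-f$ is a coboundary in $\cT$. Locally, smooth forms and currents with
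values in $\cK_\bullet$ have the same cohomology, by the Dolbeault lemma. So
$\xi-f$ is locally the coboundary of a smooth cochain. Then $\xi_0-f$ is
locally the image under $d$ of a smooth section of $\cK_1$, and therefore
$\varphi=f$ on $Y_a^*$.

Next assume $\lambda\ge0$, and let $f$ be a polynomial vanishing on $Y_a^*$.
Repeat the construction one degree higher, starting with sections $u_{x_0}$ of
$\cK_1$ such that $du_{x_0}=f$. It yields an element of $\cT^{-1}$ with
coboundary $f$. By Lemma \ref{vanishing}, $f$ vanishes on $X_a^*$.

Finally, if $\lambda\ge1$, the characteristic function of a connected component
of $Y_a^*$ is the restriction of a polynomial $f$. Then $f(f-1)$ vanishes on
$Y_a^*$, hence on the irreducible variety $X_a^*$. Thus $f=1$ on $X_a^*$.
\end{proof}

We shall use the following consequence of the rank theorem. If an analytic
space of dimension at most $D$ is mapped holomorphically to $\C^n$, then the
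fibres have dimension at most $D-n$ outside a countable union of locally closed
complex submanifolds of dimension less than $n$. Every component of $Y_a$ has
dimension at least $\dim X+\dim W-n$. Applying the remark to the difference
map, we obtain:
\begin{equation}\label{dense}
\parbox{0.85\textwidth}{if $X^\circ\subset X$ and $W^\circ\subset W$ are dense
Zariski open sets, then $Y_a\cap(X^\circ+a)\cap\exp^{-1}(W^\circ)$ is dense in
$Y_a$ for general $a$.}
\end{equation}
This does not require $\bar W$ to be transversal. We now drop that assumption
and return to the notation of the introduction.

\begin{theorem}\label{main}
Let $(X,W)$ be a free pair and $Z$ an irreducible component of $\exp^{-1}(W)$.
For all $a\in\C^n$ outside a set of Hausdorff dimension at most $2n-2$, the
following holds.
\begin{enumerate}
\item If $e(X,W)<0$, then $Y_a$ is empty.
\item If $e(X,W)=0$, then $Y_a$ is Zariski dense in $X+a$ and has infinitely
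many irreducible components.
\item If $e(X,W)>0$, then $Y_a$ is Zariski dense in $X+a$ and irreducible.
Every holomorphic function of polynomial growth on $Y_a$ is the restriction of
a rational function on $X+a$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $A$ realize the minimum $e(X,W)$. The set $\pi_A(Y_a)$ lies in the
intersection of $\overline{\pi_A(X)}+\pi_A(a)$ with
$\exp^{-1}\bigl(\overline{\pi_A(W)}\bigr)$. For general $a$ this intersection
has dimension at most $e(A)$. This proves (i). If $e(A)=0$, then $\pi_A$ is
constant on every component of $Y_a$. Since it is not constant on $X$, (ii)
will follow from the Zariski density.

Assume $e(X,W)\ge0$. By a theorem of Luxton and Qu (\cite{LQ}, Theorem 1.4),
$W$ has a dense Zariski open subset $W'$ which is a closed sch\"on subvariety
of its intrinsic torus $G'=(\C^*)^{n'}$. This means two things. The character
group of $G'$ is $\C[W']^*/\C^*$, and in some toric variety for $G'$ the
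closure $\bar W'$ is complete and the multiplication map on $G'\times\bar W'$
is smooth. The second property persists under refinement of the fan \cite{T}.
So $\bar W'$ is transversal in some smooth projective toric variety.

The coordinates of $G$ are units on $W'$, and by freeness they are
multiplicatively independent modulo constants. After a translation of $W'$ in
$G'$, the inclusion $W'\to G$ is therefore induced by a surjective homomorphism
$G'\to G$. Let $\tau:\C^{n'}\to\C^n$ be its differential. Put
$X'=\tau^{-1}(X)$ and $Z'=\exp^{-1}(W')\subset\C^{n'}$.

We claim that the number $\lambda$ attached to $(X',\bar W')$ is at least
$\min(e(X,W),1)$. Regard $\R^n$ as a subspace of $\R^{n'}$ by pulling back
characters. For a rational subspace $A'\ne0$ of $\R^{n'}$, let $A=A'\cap\R^n$.
Then
\[
\dim\pi_{A'}(X')-\dim A'=\dim\pi_A(X)-\dim A,
\]
and $\dim\pi_{A'}(W')\ge\max(\dim\pi_A(W),1)$. By Lemma \ref{kv}, cells of
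positive dimension thus contribute at least $\min(e(X,W),1)$ to
\eqref{lambda}.

For a vertex $\sigma=\{\alpha\}$ we must show that $\tilde H^0(\sigma)=0$. This
is clear if $\alpha\in\Z^{n'}$. Otherwise choose $l\geq 1$ with
$l\alpha\in\Z^{n'}$, so that $lL_\sigma-lB_\sigma$ is the divisor of
$w^{l\alpha}$. Let $f$ be a nonzero section of $-L_\sigma$ on $\bar W'$, viewed
as a rational function. Then $f^l/w^{l\alpha}$ has no poles and is constant. So
$f$ is a unit on $W'$ whose class is $\alpha$, a contradiction. The claim is
proved.

The set $Z'$ is connected. Otherwise the image of the fundamental group of $W'$
would be a proper subgroup of $\Z^{n'}$. For some prime $l$, a character not
divisible by $l$ would then have a holomorphic $l$-th root on $W'$. This root
would be an algebraic unit, which is again impossible.

It follows that $\tau(Z')$ is a connected component of the preimage of $W'$ in
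$\C^n$, and that its closure is an irreducible component of $\exp^{-1}(W)$.
These components are translates of each other. We may therefore assume that
this closure is $Z$.

Let $Y'_{a'}=(X'+a')\cap Z'$. By Lemmas \ref{tame} and \ref{extension} and by
\eqref{dense}, for general $a'$ this set is Zariski dense in $X'+a'$. If
$e(X,W)>0$, it is moreover irreducible, and its holomorphic functions of
polynomial growth are rational. The set $Y'_{a'}$ depends only on
$a=\tau(a')$, so these statements hold for general $a$. By \eqref{dense},
$\tau(Y'_{a'})$ is dense in $Y_a$ for general $a$. This gives the Zariski
density and the irreducibility of $Y_a$.

Finally, let $\varphi$ be holomorphic of polynomial growth on $Y_a$. Then
$\varphi\circ\tau$ is the restriction to $Y'_{a'}$ of a rational function $f$
on $X'+a'$. Both $Y'_{a'}$ and $\varphi\circ\tau$ are invariant under
$\ker\tau\cap2\pi i\Z^{n'}$, and by Zariski density so is $f$. This group is
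Zariski dense in $\ker\tau$. Hence $f$ descends to $X+a$.
\end{proof}

\begin{remarks}\rm\
\begin{enumerate}
\item
If $X$ is linear, then so is $X'$, and one may take $Q=1$. The rational
functions in Theorem \ref{main}(iii) are then polynomials. For $X=\C^n$ the
translation plays no role. Thus Demailly's theorem \cite{D} holds on every
component of $\exp^{-1}(W)$, whenever $W$ lies in no translate of a proper
subtorus.
\item
Lemma \ref{vanishing} holds for every translate. The restriction on $a$ is
needed to pass from $H^0(\cT)$ to functions on $Y_a$. For special $a$ the sets
$X+a$ and $Z$ may approach each other at infinity faster than any power of
$\|z\|$, and the proof of Lemma \ref{local} then fails.
\end{enumerate}
\end{remarks}

\section{An example}

\begin{proposition}\label{example}
There is a pair $(X,W)$ with $n=3$, $e(X,W)=1$ and $Z=\exp^{-1}(W)$
irreducible, which has the following properties:
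\begin{enumerate}
\item
$Y_a$ is reducible for all $a$ in a complex hypersurface of $\C^3$;
\item
for general $a$ there is a holomorphic function of polynomial growth on $Y_a$
which is not the restriction of a polynomial.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X=\{z_3=z_1z_2\}$ and $W=\{w_1+w_3=1\}$. The fundamental group of $W$ maps
onto $\Z^3$, so the manifold $Z$ is connected. The pair is free, which gives
$e(A)=1$ for $\dim A=1$. Since $X$ is not a cylinder, $\dim\pi_A(X)=2$ and
$e(A)\ge1$ for $\dim A=2$. Also $e(\R^3)=1$.

With $c=e^{a_1}$ and $c'=e^{a_3}$ we have
\[
Y_a\cong\{(x,y)\in\C^2:\ ce^x+c'e^{xy}=1\}.
\]
If $c+c'=1$, this curve contains the line $x=0$ and also has points off that
line. This proves (i).

If $c+c'\ne1$, then $|e^{xy}-1|$, and hence $|xy|$, is bounded away from zero
on the part of the curve where $|x|$ is small. So $1/x$ is holomorphic on the
curve and is $O(1+|y|)$. If it were the restriction of a polynomial $f$, then
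$xf-1$ would vanish on the curve. For general $a$ this contradicts the Zariski
density in Theorem \ref{main}.
\end{proof}

\section{Consequences}

\begin{corollary}\label{liouville}
If $e(X,W)>0$ and $a$ is general, then every bounded holomorphic function on
$Y_a$ is constant.
\end{corollary}

\begin{proof}
If $\varphi$ is bounded, so are the functions $\exp(\varphi^j)$, $j\ge1$. By
Theorem \ref{main} they come from the function field of $X+a$, so they are
algebraically dependent. A nonconstant $\varphi$ would have an image with
interior points. The functions $\exp(t^j)$ of one variable would then be
algebraically dependent, which is false.
\end{proof}

For algebraic equations with general coefficients, Khovanskii's criterion
\cite{K} is expressed through the dimensions of sums of Newton polytopes. For
exponential sums these dimensions are replaced by transcendence degrees of the
exponents. No linear independence of the exponents is assumed.

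\begin{corollary}\label{sums}
Let $S\subset\C^d$ be a closed irreducible algebraic variety, and let $g_{ij}$
be regular functions on $S$, where $1\le i\le k$ and $1\le j\le m_i$. For
nonempty $I\subset\{1,\dots,k\}$ let $r(I)$ be the transcendence degree of
$\C(g_{ij}:i\in I)$, and put $\kappa=\min_I(r(I)-|I|)$. For general $c$, the
set
\[
\Bigl\{x\in S:\ 1+\sum_{j=1}^{m_i}c_{ij}e^{g_{ij}(x)}=0
\quad(1\le i\le k)\Bigr\}
\]
is empty if $\kappa<0$, has infinitely many irreducible components if
$\kappa=0$, and is irreducible if $\kappa>0$. In the last case its holomorphic
functions of polynomial growth are rational, and the bounded ones are constant.
\end{corollary}

\begin{proof}
Let $X$ be the graph of $(g_{ij})$ over $S$, and put
\[
W=(\C^*)^d\times\prod_i\Bigl\{1+\sum_jw_{ij}=0\Bigr\},\qquad
P=(\P^1)^d\times\prod_i\P^{m_i}.
\]
Then $\bar W$ is transversal. The set in question is isomorphic to
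$(X+a)\cap\exp^{-1}(W)$, where $c_{ij}=e^{a_{ij}}$. The pair need not be free,
so we estimate $\lambda$ directly.

A cell is a product of cells, one for each factor of $P$. On a factor $\P^m$
the degree $l$ of $L_\sigma$ is a sum of $m+1$ numbers in $[0,1)$. Hence
$0\le l\le m$, with $l=0$ only at a lattice point and $l=m$ only on an open
cell. Now $\cO(-1)$ is acyclic on $\P^1$. On a hyperplane of $\P^m$, the sheaf
$\cO(-l)$ is acyclic for $0<l<m$, and it has cohomology only in degree $m-1$
for $l=m$.

Suppose that $\tilde H^q(\sigma)\ne0$. By the K\"unneth formula there is a
nonempty set $I$ such that $A_\sigma=A_I:=\bigoplus_{i\in I}\R^{m_i}$ and
$q=\sum_{i\in I}(m_i-1)$. Since $\dim\pi_{A_I}(X)=r(I)$, we obtain
$\lambda\ge\kappa$. Also $e(A_I)=r(I)-|I|$.

The assertions now follow from Lemmas \ref{tame} and \ref{extension} and from
\eqref{dense}, together with the first paragraph of the proof of Theorem
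\ref{main}, applied to $A_I$, and the proof of Corollary \ref{liouville}.
\end{proof}

\begin{thebibliography}{FLTZ}

\bibitem[B]{B} A.~Bondal, Derived categories of toric varieties,
Oberwolfach Rep. 3 (2006), 284--286.

\bibitem[CLS]{CLS} D.~Cox, J.~Little and H.~Schenck, Toric Varieties,
Amer. Math. Soc., 2011.

\bibitem[D]{D} J.-P.~Demailly, Fonctions holomorphes \`a croissance polynomiale
sur la surface d'\'equation $e^x+e^y=1$, Bull. Sci. Math. 103 (1979), 179--191.

\bibitem[EV]{EV} H.~Esnault and E.~Viehweg, Lectures on Vanishing Theorems,
Birkh\"auser, 1992.

\bibitem[FLTZ]{FLTZ} B.~Fang, C.-C.~M.~Liu, D.~Treumann and E.~Zaslow,
A categorification of Morelli's theorem, Invent. Math. 186 (2011), 79--114.

\bibitem[F]{F} M.~Frank, A Fatou--Bieberbach definition of the reals that does
not come from exponential quotients, arXiv:2612.11794.

\bibitem[FMZ]{FMZ} C.~Fuchs, V.~Mantova and U.~Zannier, On fewnomials, integral
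points, and a toric version of Bertini's theorem, J. Amer. Math. Soc. 31
(2018), 107--134.

\bibitem[G]{G} F.~Gallinaro, Exponential sums equations and tropical geometry,
Selecta Math. 29 (2023), arXiv:2203.13767.

\bibitem[H58]{H58} L.~H\"ormander, On the division of distributions by
polynomials, Ark. Mat. 3 (1958), 555--568.

\bibitem[H67]{H67} L.~H\"ormander, Generators for some rings of analytic
functions, Bull. Amer. Math. Soc. 73 (1967), 943--949.

\bibitem[H83]{H83} L.~H\"ormander, The Analysis of Linear Partial Differential
Operators I, Springer, 1983.

\bibitem[H90]{H90} L.~H\"ormander, An Introduction to Complex Analysis in
Several Variables, 3rd ed., North-Holland, 1990.

\bibitem[K]{K} A.~G.~Khovanskii, Newton polytopes and irreducible components of
complete intersections, Izv. Math. 80 (2016), 263--284.

\bibitem[LQ]{LQ} M.~Luxton and Z.~Qu, Some results on tropical
compactifications, Trans. Amer. Math. Soc. 363 (2011), 4853--4876.

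\bibitem[M]{M} B.~Malgrange, Ideals of Differentiable Functions,
Oxford Univ. Press, 1966.

\bibitem[RR]{RR} J.-P.~Rosay and W.~Rudin, Holomorphic maps from $\C^n$ to
$\C^n$, Trans. Amer. Math. Soc. 310 (1988), 47--86.

\bibitem[RST]{RST} L.~A.~Rubel, W.~A.~Squires and B.~A.~Taylor, Irreducibility
of certain entire functions with applications to harmonic analysis,
Ann. of Math. 108 (1978), 553--567.

\bibitem[S]{S} C.~Simpson, Lefschetz theorems for the integral leaves of a
holomorphic one-form, Compositio Math. 87 (1993), 99--113.

\bibitem[T]{T} J.~Tevelev, Compactifications of subvarieties of tori,
Amer. J. Math. 129 (2007), 1087--1104.

\bibitem[Y]{Y} Y.~Yomdin, The geometry of critical and near-critical values of
differentiable mappings, Math. Ann. 264 (1983), 495--515.

\bibitem[Z]{Z} B.~Zilber, Pseudo-exponentiation on algebraically closed fields
of characteristic zero, Ann. Pure Appl. Logic 132 (2005), 67--95.

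\end{thebibliography}

\end{document}
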